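# Kahn's conjecture on the chromatic index of hypergraphs is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kahn conjectured in 1996 that the fractional chromatic index, the chromatic index and the list chromatic index of a hypergraph of bounded rank are asymptotically equal. He proved this for rank 2. We show that both equalities fail for every rank $k\ge3$, and that both ratios can be as large as $(1-o(1))\ln k$. We also show that the first equality holds in every rank if the minimum edge multiplicity $m$ tends to infinity. For each $k\ge 3$, the worst relative error has order exactly $m^{-1/2}$.

## 1. Introduction

Hypergraphs are finite and may have parallel edges. The *rank* is the largest size of an edge. We write $\Delta$, $\chi'$ and $\chi'_\ell$ for the maximum degree, the chromatic index and the list chromatic index. The *fractional chromatic index* $\chi'_f$ is the least $\chi$ for which some random matching contains each edge with probability at least $1/\chi$. Always $\Delta\le\chi'_f\le\chi'\le\chi'_\ell$.

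**Conjecture** (Kahn [12]; see [15, Conjecture 2.5]). *For all $k$ and $\varepsilon>0$ there is $K$ such that every hypergraph $H$ of rank at most $k$ satisfies $\chi'_\ell(H)\le\max\{(1+\varepsilon)\chi'_f(H),K\}$.*

### Previous results

When all codegrees are $o(\Delta)$, the conjecture holds by theorems of Pippenger and Spencer [18] for $\chi'$ and of Kahn [12] for $\chi'_\ell$. Kahn [13, 14] proved it for $k=2$, where the Goldberg–Seymour conjecture, proved by Chen, Jing and Zang [7], gives a sharper bound on $\chi'$. For $k\ge3$, the survey [15] describes even the version for $\chi'$ as wide open.

Füredi, Kahn and Seymour [10] proved that $\chi'_f\le(k-1+1/k)\Delta$, so Kahn's conjecture predicts the same asymptotic bound for $\chi'$. This prediction is a case of the Alon–Kim conjecture [2]. After progress by Frederickson, Hao and Kelly [8], a proof of the Alon–Kim conjecture appeared in a recent preprint of Qiao, Lu and Song [19]. These results compare $\chi'$ with $\Delta$ and leave Kahn's conjecture open.

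Boyadzhiyska, Lang, Lo and Molloy [5] studied simultaneous edge-colourings of a fixed number of graphs, which form a class of bounded-rank problems with large codegrees. They proved that $\chi'_\ell=\chi'+o(\Delta)$ for this class, as Kahn's conjecture predicts.

### New results

We disprove both halves of the conjecture in the smallest possible rank.

**Theorem 1.** *There is an absolute constant $\varepsilon_0>0$ such that the following hold.*

*(a) For all integers $d\ge2$ and $m\ge1$, there is a 3-uniform hypergraph, with all edge multiplicities at least $m$, for which*
$$\chi'_f=\Delta=3dm\qquad\text{and}\qquad \chi'\ge(1+\varepsilon_0/\sqrt m)\,\Delta .$$

*(b) For all sufficiently large $d$, there is a 3-uniform hypergraph for which*
$$\chi'=\Delta=3d\qquad\text{and}\qquad\chi'_\ell\ge(1+\varepsilon_0)\,\Delta .$$

Adding private vertices to every edge gives $k$-uniform counterexamples without parallel edges for each $k\geq4$. The conjecture also fails if $1+\varepsilon$ is replaced by any absolute constant.

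**Theorem 2.** *Let $k$ be sufficiently large and put $\gamma_k=\ln k-16\ln\ln k$. There are $k$-uniform hypergraphs $H_1,H_2$, without parallel edges and of arbitrarily large maximum degree, such that*
$$\chi'(H_1)\ge\gamma_k\,\chi'_f(H_1)\qquad\text{and}\qquad\chi'_\ell(H_2)\ge\gamma_k\,\chi'(H_2).$$

Our positive result matches the dependence on $m$ in Theorem 1(a). It assumes nothing about codegrees or the number of vertices.

**Theorem 3.** *If $H$ has rank at most $k$ and every edge has multiplicity at least $m>k^2$, then*
$$\chi'(H)\le\left\lceil\frac{\sqrt m+k}{\sqrt m-k}\,\chi'_f(H)\right\rceil .$$
*Moreover, $H$ can be coloured from any lists of this size, provided that parallel edges have equal lists.*

Theorem 1 also marks a limit to the results of [5]. Given $H$, take a star with one leaf for each edge of $H$. For $v\in V(H)$, let $G_v$ be the substar corresponding to the edges through $v$. Simultaneous edge-colourings of the graphs $G_v$ are exactly edge-colourings of $H$. Hence the bound $\chi'_\ell=\chi'+o(\Delta)$ of [5] fails if the number of graphs is unrestricted, even for stars with each edge in only three of the graphs.

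### Method

Section 2 describes a set system $(M_\omega)$ that covers its ground set perfectly in the fractional sense but poorly in the integral sense. We realise the $M_\omega$ as large induced matchings, in the spirit of Ruzsa and Szemerédi [20]. We then force the colour classes to be close to these matchings. In rank 3 we use two ideas from hardness of approximation: the long code [3] and degree reduction by expanders [17]. Theorem 3 is proved by a greedy algorithm whose potential function is a largest eigenvalue.

We write $y_+=\max\{y,0\}$.

## 2. A covering problem

Let $t\ge3$ and $d\ge2$ be integers, let $n$ be a positive multiple of $d$, and put $D=td$. A map $[n]\to[d]$ is *balanced* if its fibres have equal size. Let $\Pi$ be a nonempty multiset containing each balanced map equally often, with copies regarded as distinct. Define
$$X=\mathbb Z_t^n,\qquad \Omega=[n]\times\mathbb Z_t,\qquad E=X\times\Pi\times[d].$$
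For $\omega=(i,a)\in\Omega$, put
$$M_\omega=\{(x,\pi,j)\in E:\ x_i=a,\ \pi(i)=j\}.$$
Each $M_\omega$ has size $|E|/D$, and each $e\in E$ lies in $|\Omega|/D$ of these sets. If $n=d$, the $D$ sets $M_\omega$ partition $E$.

For a sequence $(\omega_c)_{c\in\mathcal C}$ in $\Omega$, let $Z_e$ be the number of $c$ with $e\in M_{\omega_c}$.

**Lemma 4.** *Fix $t,d,q$ and let $n\to\infty$. For a uniformly random $e\in E$, the following hold uniformly over all sequences of length $q$.*

*(a) $\Pr(Z_e=0)\ge(1-1/d)^{q/t}-o(1)$.*

*(b) If $m$ is a positive integer with $mD\le q$, then*
$$\mathbb E(m-Z_e)_+\ge\sqrt m/17-(q/D-m)-o(1).$$

*Proof.* Let $r(i,a)$ be the number of occurrences of $(i,a)$ in the sequence. Then $Z=Z_e$ is the sum of the variables $Y_i=r(i,x_i)\mathbf 1[\pi(i)=j]$. At most $q$ coordinates $i$ contribute. On these coordinates, the joint law of the indicators $\mathbf 1[\pi(i)=j]$ tends to that of independent Bernoulli variables of mean $1/d$. At a cost of $o(1)$ we may use this limiting law, so that the $Y_i$ are independent.

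(a) Let $y_i\in[0,1]$ be the fraction of $a$ with $r(i,a)>0$. Then $\Pr(Y_i=0)=1-y_i/d\ge(1-1/d)^{y_i}$, and $\sum y_i\le q/t$.

(b) Replacing $r$ by $\min\{r,m\}$ does not change $(m-Z)_+$. So assume that $Y_i\le m$, and put $\lambda=\mathbb EZ\le q/D$. If $\lambda\le m/2$, then $\mathbb E(m-Z)_+\ge m/2$ and we are done.

Otherwise, take independent copies $Y_i'$ and put $R=\sum|Y_i-Y_i'|$. Since $\Pr(Y_i=0)\ge1/2$, we have $\mathbb ER\ge\lambda>m/2$. Also $\operatorname{Var}R\le m\,\mathbb ER\le2(\mathbb ER)^2$. Hölder's inequality gives
$$\mathbb E\sqrt R\ge(\mathbb ER)^{3/2}(\mathbb ER^2)^{-1/2}\ge\sqrt{m/6}.$$
The differences $Y_i-Y_i'$ are independent, symmetric and integer-valued. Khintchine's inequality $\mathbb E|\sum\pm a_i|\ge(\frac13\sum a_i^2)^{1/2}$ therefore gives
$$4\,\mathbb E(\lambda-Z)_+=2\,\mathbb E|Z-\lambda|\ge\mathbb E\Big|\sum(Y_i-Y_i')\Big|\ge\mathbb E\sqrt{R/3}\ge\sqrt{m/18}.$$
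Finally, $(m-Z)_+\ge(\lambda-Z)_+-(q/D-m)$ and $4\sqrt{18}<17$. ∎

**Lemma 5.** *Fix $t$, $K$, $\theta\in(0,1)$ and an integer $\rho>1/\theta$. Let $n=d\to\infty$, let $D\le q\le KD$, and let $|\mathcal C|=\rho q$. There are lists $L(e)\subseteq\mathcal C$, for $e\in E$, of size at least $q$ with the following property. For every sequence $(\omega_c)_{c\in\mathcal C}$, the fraction of $e\in E$ that lie in no $M_{\omega_c}$ with $c\in L(e)$ is at least $(1-\theta)^{\rho q/D}-o(1)$.*

*Proof.* Put each colour in each list independently with probability $\theta$. A given list has fewer than $q$ colours with probability $o(1)$. If it does, replace it by $\mathcal C$.

Fix a sequence. The average of $Z_e$ is $\rho q/D$. By convexity of $z\mapsto(1-\theta)^z$, the fraction in question has expectation at least $(1-\theta)^{\rho q/D}-o(1)$. The lists are independent and $|E|\ge3^d$. By Hoeffding's inequality, the fraction falls $1/d$ below its expectation with probability at most $\exp(-2\cdot3^d/d^2)$. There are only $D^{\rho q}=\exp(O(d\ln d))$ sequences, so a union bound finishes the proof. ∎

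## 3. Rank three: proof of Theorem 1

In this section $t=3$, and all constants implicit in $O(\cdot)$ are absolute.

### 3.1 A dictatorship test

A *triple* is a set $\{x,x+s,x-s\}\subseteq X$ with $s\in\{\pm1\}^n$. Each $x$ lies in $2^{n-1}$ triples. For $\omega=(i,a)$, the function $f_\omega(x)=\mathbf 1[x_i=a]$ sums to 1 on every triple. The following converse is a form of the Friedgut–Kalai–Naor theorem [9, 1].

**Lemma 6.** *If $f:X\to\{0,1\}$ sums to 1 on all but a fraction $\delta$ of the triples, then $f$ differs from some $f_\omega$ on a fraction $O(\delta)$ of $X$.*

*Proof.* We may assume that $\delta$ is smaller than a suitable absolute constant. The mean $\mu$ of $f$ satisfies $|3\mu-1|\le2\delta$.

The *level* of a character of $X$ is the number of coordinates on which it depends. Let $w_j$ be the sum of the squared absolute values of the Fourier coefficients of $f$ at level $j$. Then $\mathbb Ef(x)f(x+s)=\sum_j(-1/2)^jw_j$, so
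$$4\delta\ge\operatorname{Var}\big(f(x)+f(x+s)+f(x-s)\big)=3\sum_{j\ge1}\big(1+2(-\tfrac12)^j\big)w_j\ge\tfrac94\sum_{j\ge2}w_j .$$
Write $f=g+h$, where $g=\mu+\sum_ig_i(x_i)$ is the part of level at most 1 and each $g_i$ has mean zero. Then $\|h\|_2^2=O(\delta)$. The numbers $a_i=\|g_i\|_2^2$ sum to $2/9+O(\delta)$.

Since $f^2=f$, we have $g^2-g=h(1-2f)+h^2$, and so $\|g^2-g\|_1=O(\sqrt\delta)$. By hypercontractivity, every function $F$ on $\mathbb Z_3^n$ of level at most 2 satisfies $\|F\|_2=O(\|F\|_1)$; see [16, Chapter 10]. Hence $\|g^2-g\|_2^2=O(\delta)$.

The level-2 part of $g^2-g$ is $2\sum_{i<j}g_ig_j$. Assuming that $a_1$ is the largest $a_i$, we obtain
$$\Big(\sum_ia_i\Big)\Big(\sum_{i>1}a_i\Big)\le\sum_{i\ne j}a_ia_j=O(\delta).$$
Thus $\|f-\mu-g_1\|_2^2=O(\delta)$. Round $\mu+g_1$ to the nearer of 0 and 1. This gives a function of $x_1$ that differs from $f$ on a fraction $O(\delta)$ of $X$. Its mean is a multiple of $1/3$ and equals $1/3+O(\delta)$, so it is some $f_{(1,a)}$. ∎

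### 3.2 Selectors

Choose $\Pi$ so that $P=|\Pi|$ is a large multiple of $3\cdot2^{n-1}$, and put $N=|X|P$. Thus $|E|=Nd$.

Take a cubic graph with $P$ edges in which every set $A$ of at most half the vertices sends at least $h_0|A|$ edges to its complement. Such graphs exist for an absolute constant $h_0>0$ by [4]. Replace every edge by a path of length 6. Call the resulting graph $\Gamma$, and call its vertices *nodes*. It is bipartite. Call the class containing the original vertices *positive* and the other class *negative*. There are $2P$ positive nodes of degree 2, and there are $3P$ negative nodes, all of degree 2.

We need the following property.

**(E)** If a 2-colouring of the nodes has $u$ bichromatic edges, then it is constant outside a set of $O(u)$ nodes.

Indeed, at most $u$ of the paths are not monochromatic. So all but $u/h_0$ of the original vertices have the same colour, and all but $u+3u/h_0$ paths have that colour throughout.

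We now define a hypergraph $S$, the *selector*. Take disjoint copies $\Gamma_x$ of $\Gamma$, for $x\in X$.

- The vertices of $S$ are the edges of all the $\Gamma_x$, together with $P/2^{n-1}$ copies of each triple. There are $6N+N/3\le7N$ vertices.
- Each node of $\Gamma_x$ gives an edge of $S$, consisting of its incident edges in $\Gamma_x$. We identify the node with this edge.
- Exactly $P$ copies of triples contain $x$. Add these as third vertices to $P$ of the positive degree-2 nodes of $\Gamma_x$, one each.

Name the other $P$ positive degree-2 nodes of $\Gamma_x$ as $v^+(x,\pi)$, for $\pi\in\Pi$. Name $P$ of its negative nodes $v^-(x,\pi)$. These named edges of $S$ have size 2.

For $\omega\in\Omega$, let $S(\omega)$ consist of the positive nodes of each $\Gamma_x$ with $f_\omega(x)=1$ and the negative nodes of each $\Gamma_x$ with $f_\omega(x)=0$. This is a perfect matching of $S$.

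**Lemma 7.** *There is an absolute constant $C$ such that every matching $M$ of $S$ that misses $u$ vertices satisfies $|M\,\triangle\,S(\omega)|\le Cu$ for some $\omega$.*

*Proof.* Give value 1 to the positive nodes in $M$ and to the negative nodes outside $M$. Give value 0 to all other nodes. An edge of $\Gamma_x$ is bichromatic exactly when $M$ misses it. By (E), there is $f:X\to\{0,1\}$ such that the nodes of each $\Gamma_x$ have value $f(x)$, with $O(u)$ exceptional nodes in total.

If a copy of a triple is covered by $M$ and none of its three nodes is exceptional, then $f$ sums to 1 on that triple. So Lemma 6 applies with $\delta=O(u/N)$. It shows that $f$ agrees with some $f_\omega$ outside $O(u/P)$ points $x$. The graphs $\Gamma_x$ at these points contain $O(u)$ nodes in total. On every other non-exceptional node, $M$ and $S(\omega)$ agree. ∎

### 3.3 The hypergraph

Take two disjoint selectors $S_0$ and $S_2$. Add $3N$ *external* vertices $(x,\pi)_r$, where $x\in X$, $\pi\in\Pi$ and $r\in\{0,1,2\}$. For $r\in\{0,2\}$, enlarge the named edges of $S_r$ by adding $(x,\pi)_r$ to $v^-(x,\pi)$ and adding $(x,\pi)_1$ to $v^+(x,\pi)$.

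For $e=(x,\pi,j)\in E$, let $s\in\{0,1\}^n$ be the indicator vector of $\pi^{-1}(j)$. Add the *light edge*
$$\{(x,\pi)_0,\ (x+s,\pi)_1,\ (x+2s,\pi)_2\},$$
which we identify with $e$.

Give the positive nodes multiplicity $dm$, the negative nodes multiplicity $2dm$, and the light edges multiplicity $m$. Call the result $H$. It has rank 3. To make it 3-uniform, add one new vertex to each class of parallel edges of size 2. This changes none of the parameters in Theorem 1, and we ignore these vertices.

For $\omega=(i,a)$ and $r\in\{0,2\}$, let $T_r(\omega)$ be the copy of $S((i,a+r))$ in $S_r$. The external vertices it covers are the $(y,\pi)_r$ with $y_i\ne a+r$ and the $(y,\pi)_1$ with $y_i=a+r$. So the light edge $(x,\pi,j)$ is disjoint from all edges of $T_r(\omega)$ exactly when
$$x_i+rs_i=a+r\quad\text{and}\quad x_i+s_i\ne a+r .$$
These conditions are contradictory if $s_i=0$, and they reduce to $x_i=a$ if $s_i=1$. This proves the key property of the construction:

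**(I)** For each $r\in\{0,2\}$, the light edges disjoint from all edges of $T_r(\omega)$ are exactly those in $M_\omega$.

The set $M_\omega$ is a matching, and it covers exactly the vertices $(y,\pi)_r$ with $y_i=a+r$, for $r=0,1,2$. Hence $T_0(\omega)\cup M_\omega\cup T_2(\omega)$ is a perfect matching.

For uniformly random $\omega$, this perfect matching contains a given positive node, negative node or light edge with probability $1/3$, $2/3$ or $1/(3d)$, respectively. These are the multiplicities divided by $3dm$. Therefore $H$ is regular and
$$\chi'_f(H)=\Delta=3dm.$$
If $n=d$ and $m=1$, then $|\Omega|=\Delta$, and these perfect matchings show that $\chi'(H)=\Delta$.

**Lemma 8.** *Let $r\in\{0,2\}$. Suppose that a proper edge-colouring of $H$ uses on $S_r$ only colours from a set $\mathcal C_r$ of size $q$. Then there are $\omega_c$, for $c\in\mathcal C_r$, such that at most $7CN(q-\Delta)$ copies of light edges $e$ receive a colour $c\in\mathcal C_r$ with $e\notin M_{\omega_c}$.*

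*Proof.* Let $u_c$ be the number of non-external vertices of $S_r$ missed by colour $c$. Each such vertex has degree $\Delta$ and lies only in edges of $S_r$. Hence $\sum_{c\in\mathcal C_r}u_c\le7N(q-\Delta)$.

By Lemma 7, colour $c$ appears on all but $Cu_c$ nodes of some $T_r(\omega_c)$. By (I), a light edge of colour $c$ outside $M_{\omega_c}$ meets a node of $T_r(\omega_c)$, and $c$ cannot appear on that node. Each node contains at most one external vertex, so it meets at most one light edge of colour $c$. Thus colour $c$ contributes at most $Cu_c$ to the count. ∎

*Proof of Theorem 1(a).* Put $q=\lfloor(1+\varepsilon_0/\sqrt m)\Delta\rfloor$, and take $n$ large in terms of $d$ and $m$. Suppose that $H$ has a proper edge-colouring with $q$ colours, and apply Lemma 8 with $r=0$ and the whole palette.

The $m$ copies of a light edge $e$ have distinct colours, so at least $(m-Z_e)_+$ of them are counted in Lemma 8. Dividing by $|E|=Nd$ and using Lemma 4(b), we get
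$$\frac{\sqrt m}{17}-\varepsilon_0\sqrt m-o(1)\le\frac{7C(q-\Delta)}d\le21C\varepsilon_0\sqrt m .$$
This is false when $\varepsilon_0$ is a small absolute constant and $n$ is large. ∎

*Proof of Theorem 1(b).* Take $n=d$, $m=1$ and $q=\lfloor(1+\varepsilon_0)\Delta\rfloor$. Let $\mathcal C_0,\mathcal C_2$ be disjoint sets of $q$ colours, and give every edge of $S_r$ the list $\mathcal C_r$. Give the light edges the lists from Lemma 5, with $\mathcal C=\mathcal C_0\cup\mathcal C_2$, $\rho=2$ and $\theta=2/3$.

If $H$ can be coloured from these lists, then Lemma 8 applies to both selectors and supplies a sequence $(\omega_c)_{c\in\mathcal C}$. Comparing with Lemma 5 gives
$$3^{-2(1+\varepsilon_0)}-o(1)\le\frac{14C(q-\Delta)}d\le42C\varepsilon_0 .$$
This is false for small $\varepsilon_0$ and large $d$. ∎

## 4. Large rank: proof of Theorem 2

A selector controls only those matchings that are nearly perfect. In large rank we can control every matching.

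Let $t$ be large, and put
$$b=\lceil\ln t\rceil,\qquad\sigma=b^4/t^2,\qquad\zeta=b^{12}/t^2 .$$
Let $U=X\times\Pi\times\{0,1\}$, with the uniform probability measure $\mu$. The *label* of a point of $U$ is its $X$-component. For $\omega=(i,a)$, let $W_\omega$ be the set of points whose label satisfies $x_i=a$. A *block* is a $t$-subset of $U$ that meets every $W_\omega$ exactly once.

**Lemma 9.** *If $t$ is sufficiently large, then for all $d,n,\Pi$ there is a family $\mathcal K$ of blocks such that:*

*(i) at most $t^{-2}|U|$ points lie in more than $2t$ blocks of $\mathcal K$;*

*(ii) if $I\subseteq U$ meets each block of $\mathcal K$ at most once, then $\mu(I\setminus W_\omega)\le\zeta$ for some $\omega$.*

*Proof.* In this proof, $o(1)$ refers to $t\to\infty$ and is uniform in the other parameters. Note that $\sigma|U|$ is an integer, since $n\ge2$.

For sets $A,B$ of measure $\sigma$, write $\alpha_\omega=\mu(A\cap W_\omega)/\sigma$ and $\beta_\omega=\mu(B\cap W_\omega)/\sigma$. Call $A,B$ *separated* if they are disjoint and $\min\{\alpha_\omega,\beta_\omega\}\le b^{-3}$ for every $\omega$.

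**Step 1: an entropy bound.** We argue as in [11]. The label of a uniform point of $A$ has entropy at least $\ln(\sigma t^n)$. By subadditivity of entropy,
$$\sum_\omega\alpha_\omega\ln(t\alpha_\omega)\le\ln(1/\sigma)\le2b.$$
Also $\sum_\omega(\alpha_\omega-1/t)=0$. Taylor's theorem gives
$$y\ln(ty)-y+1/t\ge\frac{(y-1/t)^2}{2\max\{y,1/t\}}\qquad(y\ge0).$$
Hence, for every $\tau\ge1/t$,
$$\sum_{\omega:\ \alpha_\omega\le\tau}(\alpha_\omega-1/t)^2\le4\tau b. \tag{1}$$

**Step 2: if $\mu(I\setminus W_\omega)>\zeta$ for every $\omega$, then $I$ contains a separated pair.**

Suppose first that $\mu(I\cap W_\omega)\ge\sigma$ for some $\omega$. Choose $A\subseteq I\cap W_\omega$ and $B\subseteq I\setminus W_\omega$, both of measure $\sigma$. Then $\beta_\omega=0$, and $\alpha_{\omega'}\le t^{-2}/\sigma=b^{-4}$ for every $\omega'\ne\omega$.

Otherwise, choose any $A\subseteq I$ of measure $\sigma$. By (1) with $\tau=1$, at most $5b^7$ indices $\omega$ have $\alpha_\omega>b^{-3}$. Remove $A$ and the corresponding sets $W_\omega$ from $I$. What remains has measure at least $\zeta-(5b^7+1)\sigma\ge\sigma$, and we choose $B$ inside it.

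**Step 3: a random block meets both sets of a separated pair with probability at least $t^2\sigma^2/50$.**

Generate a block $(u_1,\dots,u_t)$ as follows. Independently for each $i$, let the $i$th coordinates of the $t$ labels form a uniformly random permutation of $\mathbb Z_t$. Then choose the points independently and uniformly, subject to having these labels.

Let $f(x)$ and $g(x)$ be the densities of $A$ and $B$ among the points with label $x$. Both functions have mean $\sigma$ and squared $L^2$-norm at most $\sigma$. Write $f^{=j}$ for the part of $f$ at Fourier level $j$. In each coordinate, the labels of $u_1,u_2$ form a uniform pair of distinct elements. Thus
$$\Pr(u_1\in A,\ u_2\in B)=\sum_{j\ge0}\Big(\frac{-1}{t-1}\Big)^j\langle f^{=j},g^{=j}\rangle .$$
The term $j=0$ is $\sigma^2$. The terms with $j\ge2$ total at most $\sigma/(t-1)^2=o(\sigma^2)$ in absolute value. For $j=1$,
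$$\langle f^{=1},g^{=1}\rangle=t\sigma^2\sum_\omega(\alpha_\omega-1/t)(\beta_\omega-1/t).$$
Split the last sum into the indices with $\alpha_\omega\le b^{-3}$ and the rest, for which $\beta_\omega\le b^{-3}$. By Cauchy–Schwarz and (1), each part has absolute value at most $(4b^{-2}\cdot4b)^{1/2}=o(1)$. Therefore
$$\Pr(u_1\in A,\ u_2\in B)=(1+o(1))\sigma^2. \tag{2}$$

The permanent inequality of Carlen, Lieb and Loss [6] states the following. For a uniformly random permutation $(a_1,\dots,a_t)$ of $\mathbb Z_t$ and nonnegative functions $F_j$ on $\mathbb Z_t$,
$$\mathbb E\prod_jF_j(a_j)\le\prod_j\|F_j\|_2,$$
with norms taken under the uniform probability measure. Condition on the labels and then apply this inequality one coordinate at a time. This gives $\mathbb E\prod_jF(u_j)\le\|F\|_2^t$ for every $F:U\to[0,\infty)$.

Let $R_A,R_B$ be the numbers of points of the block in $A$ and $B$. Take $F=t^{1/3}$ on $A\cup B$ and $F=1$ elsewhere. Then
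$$\mathbb E\,t^{(R_A+R_B)/3}\le(1+2\sigma t^{2/3})^{t/2}\le2,$$
so $\Pr(R_A+R_B\ge15)\le2t^{-5}$. Together with (2), this gives
$$(1+o(1))t^2\sigma^2=\mathbb E R_AR_B\le49\Pr(R_AR_B>0)+2t^{-3}.$$
Since $t^2\sigma^2=b^8/t^2$, Step 3 follows.

**Step 4: sampling.** Let $\mathcal K$ consist of $|U|$ independent random blocks. There are at most $(\mathrm e/\sigma)^{2\sigma|U|}\le\exp(4b\sigma|U|)$ separated pairs. For each pair, the probability that no block meets both sets is at most $\exp(-b^4\sigma|U|/50)$. By a union bound and Step 2, (ii) holds with probability $1-o(1)$.

The number of blocks through a given point is binomial with mean $t$, so it exceeds $2t$ with probability at most $\mathrm e^{-t/3}$. By Markov's inequality, (i) also holds with probability $1-o(1)$. ∎

*Proof of Theorem 2.* Put $t=\lfloor(k-2)/4\rfloor$. Regard $e=(x,\pi,j)\in E$ as a graph edge with ends
$$(x,\pi,0)\quad\text{and}\quad(x+s',\pi,1),$$
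where $s'$ is the indicator vector of $[n]\setminus\pi^{-1}(j)$. This gives a simple $d$-regular graph on $U$. The edges with both ends in $W_\omega$ are exactly those of $M_\omega$, and they form a perfect matching of $W_\omega$.

Take $\mathcal K$ from Lemma 9. Discard each $e$ that has an end in more than $2t$ blocks. This discards at most $2t^{-2}|E|$ edges. Define a hypergraph $H$ on $U\cup\mathcal K$ by replacing each remaining $e$ with the set consisting of its two ends and all blocks containing an end. These sets are distinct and have size at most $4t+2\le k$. Pad them to size $k$ with private vertices. Note that $\Delta(H)\ge d/2$.

Each block meets $W_\omega$ once, so the remaining edges of $M_\omega$ form a matching of $H$. Thus $\chi'_f(H)\le D$, and $\chi'(H)\le D$ if $n=d$.

Conversely, consider any matching of $H$. The two ends of an edge lie in a common $W_\omega$, so they never lie in a common block. The set of all ends of the matching therefore meets each block at most once. By Lemma 9:

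**(M)** Every matching of $H$ has at most $\zeta|U|=2\zeta|E|/d$ edges outside some $M_\omega$.

Put $\gamma=\ln t-15\ln\ln t$ and $q=\lfloor\gamma D\rfloor$. For large $k$ we have $\gamma\ge\gamma_k$, and $\mathrm e^{-\gamma}=(\ln t)^{15}/t$.

For $H_1$, take $d$ large and then $n$ large. Suppose that $H$ has a proper edge-colouring with $q$ colours. Choose $\omega_c$ for each colour class by (M). Every $e$ with $Z_e=0$ is either discarded or counted in (M) for its own colour. Lemma 4(a) now gives
$$\tfrac12\mathrm e^{-\gamma}\le2t^{-2}+2\zeta q/d=O\big((\ln t)^{13}/t\big), \tag{3}$$
a contradiction. Hence $\chi'(H)>\gamma D$.

For $H_2$, take $n=d$ large. Use the lists of Lemma 5 with $\theta=1/b$ and $\rho=b+1$. Since $\gamma\le b-1$,
$$(1-\theta)^{\rho q/D}\ge\exp\Big(-\gamma\,\frac{b+1}{b-1}\Big)\ge\mathrm e^{-\gamma-2}.$$
A colouring from these lists has at most $\rho q$ colour classes. So (M) would give
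$$\tfrac12\mathrm e^{-\gamma-2}\le2t^{-2}+2\zeta\rho q/d=O\big((\ln t)^{14}/t\big),$$
again a contradiction. Hence $\chi'_\ell(H)>\gamma D$. ∎

## 5. Large multiplicities: proof of Theorem 3

We may assume that $H$ is connected. Let $\mathcal E$ be its set of distinct edges, with multiplicities $m_e\ge m$ and lists $L(e)$. Write $e\sim f$ if $e,f\in\mathcal E$ are distinct and intersect. Put
$$\chi=\chi'_f(H),\qquad p_e=m_e/\chi,\qquad\eta=1/\sqrt m,\qquad\kappa=\eta\chi .$$
By thinning an optimal random matching, we obtain a random matching $J\subseteq\mathcal E$ with $\Pr(e\in J)=p_e$ for all $e$. Any edge meets at most $k$ edges of a matching, so $\sum_{f\sim e}p_f\le k$. Also $\kappa p_e\ge1/\eta$.

**The potential.** For $h,\phi\in\mathbb R^{\mathcal E}$, define $\|\phi\|^2=\sum_ep_e\phi_e^2$ and
$$Q_h(\phi)=\sum_ep_eh_e\phi_e^2+2\kappa\sum_{\{e,f\}:\,e\sim f}p_ep_f\phi_e\phi_f,\qquad\lambda(h)=\max_{\phi\ne0}\frac{Q_h(\phi)}{\|\phi\|^2}.$$
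Vectors supported on one edge show that $h_e\le\lambda(h)$ for all $e$. The inequality $2\phi_e\phi_f\le\phi_e^2+\phi_f^2$ gives $\lambda(0)\le\kappa k$.

**Lemma 10.** *For every $h\in\mathbb R^{\mathcal E}$ and $A\subseteq\mathcal E$, there is a matching $M\subseteq A$ such that the vector*
$$h'_e=h_e+(1-\eta k)\mathbf 1[e\in A]-\mathbf 1[e\in M]/p_e$$
*satisfies $\lambda(h')\le\lambda(h)$.*

*Proof.* Write $\lambda=\lambda(h)$. By the Perron–Frobenius theorem, there is a strictly positive vector $\psi$ with
$$h_e\psi_e+\kappa\sum_{f\sim e}p_f\psi_f=\lambda\psi_e\qquad\text{for all }e.$$
Choose a matching $M\subseteq A$ of maximum weight, where $e$ has weight $\psi_e^2$.

Take any $\phi$ and write $\phi_e=\psi_ez_e$. The eigenvector equation gives the standard ground-state identity
$$\lambda\|\phi\|^2-Q_h(\phi)=\kappa\sum_{\{e,f\}:\,e\sim f}p_ep_f\psi_e\psi_f(z_e-z_f)^2. \tag{4}$$

We use level sets, as in the proof of Cheeger's inequality. For $\tau>0$, let $T=\{e\in A:z_e^2>\tau\}$. In $(M\setminus T)\cup(J\cap T)$, delete the lighter edge of every intersecting pair, breaking ties arbitrarily. The result is a matching in $A$, so it weighs no more than $M$. Taking expectations over $J$ gives
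$$\sum_{e\in T}p_e\psi_e^2-\sum_{f\in M\cap T}\psi_f^2\le\sum_{f\in M\setminus T}\ \sum_{e\in T,\,e\sim f}p_e\min\{\psi_e^2,\psi_f^2\}.$$
Integrating over $\tau\in(0,\infty)$ yields
$$\sum_{e\in A}p_e\phi_e^2-\sum_{f\in M}\phi_f^2\le\sum_{f\in M}\ \sum_{e\in A,\,e\sim f}p_e\min\{\psi_e^2,\psi_f^2\}\,(z_e^2-z_f^2)_+ . \tag{5}$$

Since $(z_e^2-z_f^2)_+\le2|z_e||z_e-z_f|\le\eta z_e^2+\eta^{-1}(z_e-z_f)^2$ and $\eta^{-1}\le\kappa p_f$, each summand on the right of (5) is at most
$$\eta p_e\phi_e^2+\kappa p_ep_f\psi_e\psi_f(z_e-z_f)^2 .$$
Each $e$ occurs with at most $k$ edges $f\in M$. Each unordered pair $\{e,f\}$ occurs at most once, because $M$ is a matching. So (4) and (5) give
$$(1-\eta k)\sum_{e\in A}p_e\phi_e^2-\sum_{f\in M}\phi_f^2\le\lambda\|\phi\|^2-Q_h(\phi).$$
This says that $Q_{h'}(\phi)\le\lambda\|\phi\|^2$. ∎

*Proof of Theorem 3.* Start with $h=0$ and process the colours one at a time. For colour $c$, apply Lemma 10 with $A=\{e:c\in L(e)\}$, give $c$ to every edge of $M$, and replace $h$ by $h'$.

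Suppose that $e$ receives $n_e$ colours in total. At the end,
$$(1-\eta k)|L(e)|-n_e/p_e=h_e\le\lambda(h)\le\lambda(0)\le\eta k\chi .$$
Since $|L(e)|\ge\frac{1+\eta k}{1-\eta k}\chi$, it follows that $n_e\ge p_e\chi=m_e$. Assign $m_e$ of these colours to the copies of $e$. Intersecting edges have received disjoint sets of colours, so the colouring is proper. ∎

## 6. The size of the gap

The factor $\ln k$ in Theorem 2 is asymptotically sharp if a vanishing fraction of the edges may be left uncoloured. For the lower bound, inequality (3) remains contradictory if a further fraction $t^{-2}$ of the edges is discarded. The upper bound is as follows.

**Proposition 11.** *Fix $k\ge2$. If $H$ has rank at most $k$ and $\chi=\chi'_f(H)\to\infty$, then all but a fraction $o(1)$ of its edges can be properly coloured with $(1+\ln k+o(1))\chi$ colours.*

*Proof.* Sample $\lceil\chi\ln k\rceil$ independent matchings from an optimal fractional colouring. Each edge is missed with probability at most $1/k$. So the number of missed edges at a given vertex has expectation at most $\chi/k$. Changing one matching changes this number by at most 1. By the bounded differences inequality, it exceeds $\chi/k+\chi^{2/3}$ with probability $o(1)$.

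Discard all edges at vertices where this happens. In expectation, this discards a fraction $o(1)$ of the edges. The remaining missed edges can be coloured greedily with at most $\chi+k\chi^{2/3}$ new colours. ∎

We have not determined the worst ratio when every edge must be coloured. For rank $k$ and $\Delta\to\infty$, the worst ratio $\chi'/\chi'_f$ is at least $(1-o(1))\ln k$ by Theorem 2, and at most $k-1+1/k$ by [19]. We conjecture that it is $(1+o(1))\ln k$ as $k\to\infty$.
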